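\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\scrW}{\mathscr{W}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfp}{\mathbf{p}}
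\newcommand{\IH}{\mathit{IH}}
\newcommand{\XBS}{X^{\mathrm{BS}}}
\newcommand{\XRBS}{X^{\mathrm{RBS}}}
\newcommand{\Xmin}{X^{\min}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\image}{image}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{$p$-adic families of intersection cohomology for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the small-slope intersection cohomology of the minimal compactification of a Shimura variety varies in flat $p$-adic families of full dimension. This holds at every dominant weight, regular or not, and includes the exceptional Shimura varieties. The small-slope part lies in the middle degree, and it is the fibre of the interior overconvergent cohomology, which is locally free there. The main inputs are purity and a comparison of intersection cohomology with cohomology relative to a Bruhat-closed part of the boundary.
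\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $Y$ be the modular curve of level $\Gamma_1(Np)$ and let $j\colon Y\to\overline{Y}$ be its compactification. Cusp forms of weight $k+2$ are captured by the parabolic cohomology, which has two descriptions:
\[
H^1_{\mathrm{par}}(Y,\mathrm{Sym}^k\Q_p^2)=H^1(\overline{Y},j_*\mathrm{Sym}^k\Q_p^2)=\image\big(H^1_c(Y,\mathrm{Sym}^k\Q_p^2)\to H^1(Y,\mathrm{Sym}^k\Q_p^2)\big).
\]
Its dependence on $k$ is governed by the following result of Hida and Ohta \cite{Hid86,Oht95}.

\begin{Theorem}[Control for parabolic cohomology]\label{thm:Hida}
Let $p\geq5$ be prime to $N$. There is a finite free $\Z_p[\![1+p\Z_p]\!]$-module whose specialisation at each $k\geq0$ is, after inverting $p$, the ordinary part of $H^1_{\mathrm{par}}(Y,\mathrm{Sym}^k\Q_p^2)$.
\end{Theorem}

On a Shimura variety $X$ of higher dimension, the two descriptions give different groups. The first becomes the intersection cohomology $\IH^{\bullet}$ of the minimal compactification, which sees the whole cohomological discrete spectrum. The second becomes the interior cohomology $H_!^{\bullet}$. The overconvergent cohomology of Ash--Stevens \cite{AS08} interpolates $H^{\bullet}$ and $H^{\bullet}_c$, and satisfies a control theorem in small slope. Neither $\IH^{\bullet}$ nor $H_!^{\bullet}$ turns short exact sequences of coefficients into long exact sequences, so they do not inherit such a theorem. This leaves the following problem: does the small-slope part of $\IH^{\bullet}$ vary in $p$-adic families, with exact control at \emph{every} dominant weight? The closest earlier results are these.

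\begin{itemize}
\item At \emph{regular} weights, intersection, interior and cuspidal cohomology agree and lie in the middle degree. Control and freeness theorems under regularity hypotheses were proved by Tilouine--Urban for $\mathrm{GSp}_4$ \cite{TU99}. For general groups, families through points of regular weight are studied by Hansen \cite[Theorems 1.1.5 and 4.5.1]{Han17} and Barrera Salazar--Williams \cite{BSW21}.
\item Urban \cite{Urb11} constructed equidimensional eigenvarieties for all groups with discrete series. He interpolates traces rather than modules, and reaches the eigensystems of non-zero Euler--Poincar\'e multiplicity.
\item Boxer--Pilloni \cite{BP} studied coherent cohomology with supports along Bruhat strata, and used slope bounds to discard all strata but one. For Shimura varieties of abelian type, they constructed eigenvarieties in this way and showed that the small-slope part of $H_!^{\bullet}$ lies in the middle degree at every weight \cite[\S1.3]{BP}.
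\item Diao--Rosso--Wu \cite{DRW} carried these support conditions over to the pro-Kummer \'etale cohomology of Siegel threefolds. They obtained free families through small-slope cuspidal points of weight $k_1\geq k_2>0$ which satisfy a multiplicity-one hypothesis.
\end{itemize}

None of these results treats intersection cohomology at non-regular weights, where residual and non-tempered representations contribute. (The vanishing theorems for $\IH^{\bullet}$ in \cite{CHZ} are of another kind: their hypothesis is placed at a prime different from the coefficient prime.) We answer the question affirmatively in \S\ref{subsection:main}.

\subsection{Main results}\label{subsection:main}
Let $(G,\mathbb{D})$ be a Shimura datum with reflex field $E$. We assume that the maximal $\R$-split torus in the centre of $G$ is $\Q$-split, as is the case for all adjoint data and all data of Hodge type. Let $p$ be a prime at which $G$ is quasi-split, and let $B=TN$ be a Borel subgroup of $G_{\Q_p}$. Let $X$ be the Shimura variety of a neat level $K=K^pK_p$, where $K_p$ is one of the Iwahori-type subgroups of \S\ref{subsection:prelim}, of arbitrary depth. Put $d=\dim X$.

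For a dominant weight $\lambda$, let $V_\lambda$ be the representation of $G$ of highest weight $\lambda$. The monoid $T^+$ of dominant elements of $T(\Q_p)$ acts on cohomology with coefficients in $V_\lambda^\vee$ through the normalised operators $U_t=\lambda(t)[K_ptK_p]$. A character $\theta\colon T^+\to\overline{\Q}_p^{\times}$ has \emph{small slope for $\lambda$} if, for each simple root $\alpha$, there is some $t\in T^+$ with
\begin{equation}\label{eq:small}
v(\theta(t))<(\langle\lambda,\alpha^\vee\rangle+1)\,v(\alpha(t)).
\end{equation}
Ordinary characters have small slope for every $\lambda$. A subscript $\theta$ denotes a generalised eigenspace.

Each face of the Borel--Serre boundary of $X$ lies over a Bruhat cell of a flag variety at $p$, and hence determines a cocharacter $\varpi$ of $T$. Let $\partial^+$ be the union of the closed faces with $\langle\lambda+\rho,\varpi\rangle>0$, and write $H^{\bullet}_+$ for cohomology relative to $\partial^+$. Our first result replaces intersection cohomology by this theory, which does have long exact sequences.

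\begin{Theorem}[Theorem \ref{thm:comparison}]\label{thm:intro-comparison}
If $\theta$ has small slope for $\lambda$, then
\[
\IH^i(V_\lambda^\vee)_\theta\cong H^i_+(V_\lambda^\vee)_\theta\qquad\text{for all }i,
\]
equivariantly for the operators $U_t$ and for an open subgroup of $\Gal_E$.
\end{Theorem}

Now let $\calU$ be a small open polydisc in weight space, of full dimension $\dim T$. Let $\Lambda$ be its ring of bounded functions and $D_\calU$ the module of distributions over it. Fix $h$ such that $(\calU,h)$ is a slope datum (\S\ref{subsection:slopes}), and put
\[
\bbH^i=\image\big(H^i_c(D_\calU)^{\leq h}\to H^i(D_\calU)^{\leq h}\big).
\]
This is a finite $\Lambda$-module with commuting Hecke and Galois actions. We write $\bbH^i_x$ for its completion at a point $x=(\lambda,\theta)$. Every such $x$ belongs to some slope datum.

\begin{Theorem}[Theorem \ref{thm:main}]\label{thm:intro-main}
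Let $\lambda$ be any dominant weight and let $\theta$ have small slope for $\lambda$.
\begin{enumerate}
\item[(i)] We have $\IH^i(V_\lambda^\vee)_\theta=0$ for $i\neq d$. The space $\IH^d(V_\lambda^\vee)_\theta$ is cuspidal, and it maps isomorphically onto $H^d_!(V_\lambda^\vee)_\theta$.
\item[(ii)] Suppose that $x=(\lambda,\theta)$ belongs to $(\calU,h)$, and let $S$ be the completion of $\Lambda$ at $\lambda$, with maximal ideal $\frakm$. Then $\bbH^i_x=0$ for $i\neq d$, the $S$-module $\bbH^d_x$ is free, and specialisation gives a Hecke- and $\Gal_E$-equivariant isomorphism
\[
\bbH^d_x/\frakm\bbH^d_x\cong\IH^d(V_\lambda^\vee)_\theta.
\]
\end{enumerate}
\end{Theorem}

In automorphic terms, this has the following consequences.

\begin{Corollary}[Corollaries \ref{cor:automorphic} and \ref{cor:families}]\label{cor:intro}
Let $\pi$ be a discrete automorphic representation of $G$ which is cohomological for $V_\lambda^\vee$ and has a refinement $\theta$ of small slope. Then $\pi$ is cuspidal and $\pi_\infty$ is in the discrete series. The pair $(\pi,\theta)$ lies on the eigenvariety of interior cohomology, and every irreducible component through it has dimension $\dim T$.
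\end{Corollary}

\begin{Remark}
The reason for flatness is simple. The obstructions to deforming a class in the weight direction are Galois-equivariant maps from degree $i$ to degree $i+1$, so they vanish when the cohomology is pure. The groups $H^{\bullet}$ and $H_c^{\bullet}$ can be interpolated but are mixed, whereas $\IH^{\bullet}$ is pure. By Theorem \ref{thm:intro-comparison}, the small-slope part of $H_+^{\bullet}$ has both properties. No perfectoid geometry and no endoscopic classification are used.
\end{Remark}

\begin{Remark}
For data of abelian type, the vanishing of $H^i_!(V_\lambda^\vee)_\theta$ for $i\neq d$ is due to Boxer--Pilloni. So is, therefore, the assertion about $\pi_\infty$ when $\pi$ is already known to be cuspidal. The inequality \eqref{eq:small} has to be strict, as the trivial representation of $\mathrm{GL}_2$ shows. We make no claim about torsion classes or about points of critical slope.
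\end{Remark}

\subsection{Outline of the paper}
In \S\ref{section:flag}, we study the dynamics of $T^+$ on flag varieties and bound the slopes of an induced representation on each Bruhat cell.

In \S\ref{section:boundary}, we apply this bound to the weighted cohomology of Goresky--Harder--MacPherson \cite{GHM} and prove Theorem \ref{thm:intro-comparison}. Killing unwanted Bruhat strata by slope bounds is the technique of \cite{BP}, which is applied to pro-Kummer \'etale cohomology in \cite[\S3.6]{DRW}. Related slope computations on the boundary appear in \cite{TU99,Urb11}. The link between weight truncations and the dynamics of Hecke correspondences goes back to \cite{GM03}, and truncations that vary from stratum to stratum are used in \cite{Mor08}.

Overconvergent cohomology relative to $\partial^+$ is set up in \S\ref{section:OC}. In \S\ref{section:main}, we prove Theorem \ref{thm:intro-main} and its corollaries. The appendix records the facts that we need on extending sheaves across a stratification.

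\section*{Conventions and notations}
\begin{itemize}
\item We fix an isomorphism $\overline{\Q}_p\cong\CC$, and normalise the valuation $v$ by $v(p)=1$.
\item $L$ is a finite extension of $\Q_p$ which splits $T$. It has ring of integers $\calO_L$ and residue field $k_L$. We enlarge it so that the characters $\theta$ under discussion are $L$-valued.
\item Roots, weights and the Weyl group $W$ are the absolute ones, and $\rho$ is half the sum of the positive roots. For weights, $\mu\geq\mu'$ means that $\mu-\mu'$ is a sum of positive roots. A dominant $\lambda$ is \emph{regular} if $\langle\lambda,\alpha^\vee\rangle>0$ for all simple $\alpha$.
\item For $t\in T(\Q_p)$, we put $\langle\mu,t\rangle=v(\mu(t))$ and extend this linearly in $\mu$. Then $T^+$ consists of the $t$ with $\langle\alpha,t\rangle\geq0$ for all positive roots $\alpha$. We fix $t_0\in T^+$ for which all these inequalities are strict.
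\item A parabolic subgroup $P$ has unipotent radical $N_P$, with Lie algebra $\frakn_P$, and Levi quotient $M_P$. The character of $P$ on $\det\frakn_P$ is $2\rho_P$. Induction is unnormalised.
\item Intersection complexes are normalised so that the local system sits in degree $0$. Frobenius elements are geometric.
\end{itemize}

\section{The flag variety}\label{section:flag}
This section is local at $p$. Its goal is the slope bound of Proposition \ref{prop:slope}.

\subsection{Preliminaries on $G$}\label{subsection:prelim}
Choose a split reductive model of $G_L$ over $\calO_L$ with maximal torus $T$. The subgroups $B$ and $N$, and their opposites $B^-$ and $N^-$, extend to this model. Let $I\subset G(\calO_L)$ be the preimage of $B(k_L)$. It has the Iwahori decomposition $I=T(\calO_L)N(\calO_L)I^-$, where $I^-=I\cap N^-(L)$.

Fix integers $c\geq1$ and $0\leq b\leq c$. Let $K_p\subset I$ be the group of elements of $G(\Q_p)\cap G(\calO_L)$ which lie in $B$ modulo $p^c$ and in $N$ modulo $p^b$. Put $N_0=N(\Q_p)\cap N(\calO_L)$. The group $K_p$ inherits an Iwahori decomposition, so for $t\in T^+$ we have
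\[
K_ptK_p=\bigsqcup_{n\in N_0/tN_0t^{-1}}ntK_p,
\]
and $t\mapsto[K_ptK_p]$ is multiplicative.

\subsection{Labels and their dynamics}
Let $\Fl$ be the variety of parabolic subgroups in a given conjugacy class, with the right action $P\cdot g=g^{-1}Pg$. By the Bruhat decomposition over $k_L$ and Hensel's lemma, the $I$-orbit of a point $y\in\Fl(L)$ contains exactly one parabolic $P'\supset T$. We call $P'$ the \emph{label} of $y$. It records the $B$-orbit of the reduction of $y$. We write $P''\preceq P'$ if $P''$ lies in the closure of $P'\cdot B$.

\begin{Lemma}\label{lem:dynamics}
Let $y\in\Fl(L)$ have label $P'$ and let $t\in T^+$. Then the label $P''$ of $y\cdot t$ satisfies $P''\preceq P'$. If $P''=P'$, then $y\cdot t\in P'\cdot N(\calO_L)\,(t^{-1}I^-t)$. If moreover $y\in P'\cdot N(\calO_L)$, then $y\cdot t\in P'\cdot N(\calO_L)$.
\end{Lemma}
\begin{proof}
Write $y=P'\cdot u\bar n$ with $u\in N(\calO_L)$ and $\bar n\in I^-$, taking $\bar n=1$ in the last case. Then
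\[
y\cdot t=P'\cdot(t^{-1}ut)(t^{-1}\bar nt),\qquad t^{-1}\bar nt\in I.
\]
So $P''$ is the label of $y'=P'\cdot t^{-1}ut$, which is an $L$-point of the Schubert cell of $P'$. The Demazure resolution is proper over $\calO_L$, so the reduction of $y'$ lies in the corresponding Schubert variety over $k_L$. Hence $P''\preceq P'$.

The cell is closed in the open $\calO_L$-subscheme $P'\cdot N_{P'}^-$ of $\Fl$, where $N_{P'}^-$ is the opposite unipotent radical. If $P''=P'$, then the reduction of $y'$ lies in this open subscheme. Thus $y'$ is an $\calO_L$-point of the cell, that is, $y'\in P'\cdot N(\calO_L)$.
\end{proof}

\subsection{Slopes of induced representations}
Let $P$ be a parabolic subgroup of $G_{\Q_p}$ and let $F$ be an irreducible $M_P$-constituent of $H^{\bullet}(\frakn_P,V_\lambda^\vee)$, with central character $\eta_F$. We say that an admissible smooth $L$-representation $\sigma$ of $M_P(\Q_p)$ is \emph{$F$-integral} if the following holds. For each compact open subgroup $K_M$ and each $K_M$-stable lattice $F^\circ\subset F$, there is a lattice in $\sigma^{K_M}$ which is preserved by $a[K_MmK_M]$ whenever $a\in L^\times$ and $m\in M_P(\Q_p)$ satisfy $amF^\circ\subset F^\circ$.

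Put $\Pi=(\Ind_{P(\Q_p)}^{G(\Q_p)}\sigma)^{K_p}$, with $(U_tf)(g)=\lambda(t)\sum_nf(gnt)$. We have $\Pi=\bigoplus_{P'}\Pi_{P'}$, where $\Pi_{P'}$ consists of the functions supported on those $g$ for which $P\cdot g$ has label $P'$. By Lemma \ref{lem:dynamics}, the operators $U_t$ are block triangular for this decomposition. Their diagonal blocks $U_t^{P'}$ therefore define an action of $T^+$ on $\Pi_{P'}$. The centre of $M_P$ is canonically identified with the centre of the Levi subgroup $M\supset T$ of $P'$.

\begin{Proposition}\label{prop:slope}
Suppose that $\sigma$ is $F$-integral, that $\theta$ has small slope for $\lambda$, and that $(\Pi_{P'})_\theta\neq0$. Then every central cocharacter $\varpi$ of $M$ satisfies
\[
\langle\eta_F+\rho_P,\varpi\rangle=-\langle\lambda+\rho,\varpi\rangle.
\]
\end{Proposition}
\begin{proof}
We first reduce to a single $K_p$-orbit, and then compute on that orbit.

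\step{Step 1: Reduction to one orbit.}
Let $\Sigma=P'\cdot N(\calO_L)$. If $y\in\Sigma\cap\Fl(\Q_p)$, then $y\cdot t_0^{-j}\to P'$ as $j\to\infty$, so $P'$ is defined over $\Q_p$. In that case $y=P'\cdot u$ for a unique $u\in N\cap N_{P'}^-$, and $u$ is both integral and $\Q_p$-rational. Hence $\Sigma\cap\Fl(\Q_p)$ is either empty or equal to $P'\cdot N_0$. Let $\Omega=(\Sigma\cap\Fl(\Q_p))\cdot K_p$, which is open in $\Fl(\Q_p)$.

The compact sets $\Fl(\Q_p)\cap\Sigma\cdot(t_0^{-j}I^-t_0^j)$ decrease to $\Sigma\cap\Fl(\Q_p)$, so they lie in $\Omega$ for large $j$. By Lemma \ref{lem:dynamics}, the operator $(U_{t_0}^{P'})^j$ then kills every $f\in\Pi_{P'}$ which vanishes over $\Omega$. Let $f\neq 0$ be a $\theta$-eigenvector. Since $\theta(t_0)\neq0$, it does not vanish over $\Omega$. Thus $P'=P\cdot g$ for some $g\in G(\Q_p)$ with $f(g)\neq0$. Conjugating by $g$, we may assume that $P=P'$ and $g=1$.

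\step{Step 2: The diagonal block.}
The value $f(1)$ lies in $\sigma^{K_M}$, where $K_M=K_p\cap M(\Q_p)$. Let $n\in N_0$ and $t\in T^+$. By Lemma \ref{lem:dynamics} and Step 1, the point $P\cdot nt$ has label $P$ if and only if it lies in $P\cdot N_0$. This means that $n\in(N_0\cap P)\,tN_0t^{-1}$. As $N_P(\Q_p)$ acts trivially on $\sigma$, we obtain
\[
\theta(t)f(1)=\lambda(t)\,\big[N_0\cap N_P:t(N_0\cap N_P)t^{-1}\big]\,[K_MtK_M]f(1).
\]
Let $\rho_M$ be half the sum of the roots of $B\cap M$. The positive roots in $\frakn_P$ have sum $\rho-\rho_M+\rho_P$, so the index has valuation $\langle\rho-\rho_M+\rho_P,t\rangle$.

Let $\mu$ be the highest weight of $F^\vee$ for $B\cap M$, and let $F^\circ$ be an $\calO_L$-form of the algebraic representation $F$. It is stable under $K_M$ and under $\mu(t)t$. Hence the eigenvalues of $\mu(t)[K_MtK_M]$ are integral, and
\begin{equation}\label{eq:bound}
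v(\theta(t))\geq\langle\lambda+\rho-\xi,t\rangle\quad\text{for all }t\in T^+,\qquad\text{where }\xi=\mu+\rho_M-\rho_P.
\end{equation}

\step{Step 3: Kostant's theorem.}
The representation $F^\vee$ occurs in $H_{\bullet}(\frakn_P,V_\lambda)$. So $\xi=w(\lambda+\rho)$ for some $w\in W$, by \cite{Kos61} applied to the Borel subgroup $(B\cap M)N_P^-$. Suppose that $w\neq1$, and choose a simple reflection $s_\alpha\leq w$ in the Bruhat order. Then
\[
\lambda+\rho-\xi\geq\lambda+\rho-s_\alpha(\lambda+\rho)=(\langle\lambda,\alpha^\vee\rangle+1)\alpha,
\]
and \eqref{eq:bound} contradicts \eqref{eq:small}. Thus $\xi=\lambda+\rho$. On the centre of $M$ we have $\rho_M=0$ and $\eta_F=-\mu$, which gives the formula.
\end{proof}

\section{Intersection cohomology and the positive boundary}\label{section:boundary}
We recall the compactifications of $X$ in \S\ref{subsection:compact} and define $H_+^{\bullet}$ in \S\ref{subsection:positive}. The comparison with intersection cohomology has a topological half (\S\ref{subsection:weighted}) and an algebraic half (\S\ref{subsection:comparison}). When $X$ is compact, the comparison is trivial.

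\subsection{Shimura varieties and their compactifications}\label{subsection:compact}
We have $X(\CC)=G(\Q)\backslash\mathbb{D}\times G(\A_f)/K$. By neatness and our assumption on the centre, its components are quotients of Hermitian symmetric domains by neat arithmetic subgroups of $G^{\mathrm{der}}(\Q)$. Moreover, the tower at $p$ is a pro-\'etale $K_p$-torsor over the canonical model of $X$. The Borel--Serre, reductive Borel--Serre and minimal compactifications are related by proper maps
\[
\XBS\xrightarrow{\ q\ }\XRBS\xrightarrow{\ \phi\ }\Xmin(\CC);
\]
see \cite{BS73,GHM}. Here $\XBS=G(\Q)\backslash\overline{\mathbb{D}}\times G(\A_f)/K$ is a compact manifold with corners, and $\overline{\mathbb{D}}=\bigsqcup_Pe(P)$, with $P$ running over the parabolic $\Q$-subgroups. Each conjugacy class of such $P$ gives a locally closed piece
\[
X_P=P(\Q)\backslash\big(N_P(\R)\backslash e(P)\big)\times G(\A_f)/K
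\]
of $\XRBS$. A \emph{face} is a connected component of $X_Q$, with $Q$ a maximal proper parabolic $\Q$-subgroup, or its preimage in $\XBS$. Its \emph{type} is the conjugacy class of $Q$. A point of $X_P$ lies in the closure of one face for each maximal $Q\supset P$. We call these the faces \emph{adjacent} to the point.

Within each $\Q$-simple factor of $G^{\mathrm{ad}}$, the types are totally ordered by decreasing dimension of the boundary component that they normalise. We number all the types $1,\dots,r$ compatibly with these orders. A connected boundary stratum $Z$ of $\Xmin$ is attached to an intersection of maximal parabolics from distinct factors. We call the corresponding faces the \emph{principal faces} of $Z$. The principal faces of the stratum below a point of $X_P$ are the adjacent faces which come last in their factor \cite[\S22]{GHM}. Hence:
\begin{enumerate}
\item[(B1)] $\phi^{-1}(Z)$ lies in the closure of each principal face of $Z$.
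\item[(B2)] Any other face whose closure meets $\phi^{-1}(Z)$ has smaller type than some principal face of $Z$.
\end{enumerate}

The variety $\Xmin$ is projective over $E$, and Hecke correspondences extend to finite correspondences on it \cite{Pin90}. Fix a finite extension $E'/E$ over which all geometric components of $X$ and all boundary strata are defined, and over which each component of $X$ has a rational special point.

\subsection{The positive boundary and Hecke operators}\label{subsection:positive}
Let $Q$ be a maximal parabolic $\Q$-subgroup. Up to a positive multiple, there is a unique $\Q$-rational central cocharacter $\varpi_Q$ of $M_Q$ which comes from $G^{\mathrm{der}}$ and has positive weights on $\frakn_Q$. We fix one for each type. Let $Y$ be a face, represented by $(z,g)\in e(Q)\times G(\A_f)$. The label $Q'$ of $Q\cdot g_p$ depends only on $Y$. Transporting $\varpi_Q$ to the Levi subgroup of $Q'$ that contains $T$, we get a cocharacter $\varpi_Y$ of $T$.

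\begin{Definition}
A face $Y$ is \emph{positive} for $\lambda$ if $\langle\lambda+\rho,\varpi_Y\rangle>0$. We write $\partial^+=\partial^+_\lambda\subset\XBS$ for the union of the closures of the positive faces.
\end{Definition}

\begin{Lemma}\label{lem:stable}
If $(z,g)$ lies on a positive face, then so does $(z,gnt)$, for all $n\in N_0$ and $t\in T^+$.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:dynamics}, the label can only go down for $\preceq$. The minimal label is the parabolic containing $B$, and its cocharacter is dominant. So going down in the Bruhat order adds a non-negative combination of positive coroots to $\varpi_Y$. Since $\lambda+\rho$ is dominant, $\langle\lambda+\rho,\varpi_Y\rangle$ does not decrease.
\end{proof}

A \emph{coefficient module} is a $\Z_p[K_p]$-module $\calL$ together with an action $t\mapsto t_*$ of $T^+$, such that $t_*\circ k=(tkt^{-1})\circ t_*$ whenever $k$ and $tkt^{-1}$ both lie in $K_p$. It defines a local system whose sections are the $G(\Q)$-invariant functions with $f(z,gk)=k_p^{-1}f(z,g)$. On sections and on singular cochains, we put
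\begin{equation}\label{eq:Hecke}
(U_tf)(z,g)=\sum_{n\in N_0/tN_0t^{-1}}n\,t_*f(z,gnt).
\end{equation}
We regard $V_\lambda^\vee$ as a coefficient module with $t_*=\lambda(t)t$. The map $f\mapsto g_pf$ identifies its local system with the one given by the action of $G(\Q)$, and turns \eqref{eq:Hecke} into $\lambda(t)[K_ptK_p]$.

By Lemma \ref{lem:stable}, the operators $U_t$ preserve the cochains which vanish on $\partial^+$. So $T^+$ acts on
\[
H^i_+(\calL)=H^i(\XBS,\partial^+;\calL),
\]
and the natural maps $H^i_c(\calL)\to H^i_+(\calL)\to H^i(\calL)$ are equivariant. We write $H^i_?$ for any one of these three theories. Geometrically, $U_t$ is induced by a map $c_{1*}c_2^*\calL\to\calL$. Here $c_1(z,g)=(z,g)$ and $c_2(z,g)=(z,gt)$ are the two maps to $X$ from the Shimura variety of level $K\cap tKt^{-1}$.

\subsection{Weighted cohomology}\label{subsection:weighted}
In this subsection, we extend scalars to $\CC$. A \emph{profile} is a function $\bfa$ from the set of faces to $\{0,\frac12,1\}$. Let $\eta$ be a weight of the split centre of $M_P$, and let $Y$ be the adjacent face given by $Q\supset P$. We say that $\bfa$ \emph{retains} $\eta$ at $Y$ if
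\[
\bfa(Y)=1,\qquad\text{or}\qquad\bfa(Y)=\tfrac12\ \text{ and }\ \langle\eta+\rho_P,\varpi_Q\rangle\geq0.
\]

The complex of special differential forms with values in $V_\lambda^\vee$ represents $Rq_*V_\lambda^\vee$ on $\XRBS$. Its restriction to $X_P$ is the de Rham complex with coefficients in $\Hom(\wedge^{\bullet}\frakn_P,V_\lambda^\vee)$. The \emph{weighted complex} $\scrW_\bfa$ is the subcomplex in which one allows only the weights that are retained at every adjacent face \cite[\S\S13--14]{GHM}. It is a complex of fine sheaves.

In \cite{GHM}, the cut-off depends only on the type of a face. The faces adjacent to a point have distinct types, so $\scrW_\bfa$ agrees locally with one of the complexes defined there. Our values $0$ and $1$ correspond to a very high and a very low cut-off. The following local results therefore apply.
\begin{enumerate}
\item[(W1)] On $X_P$, the sheaf $R^bq_*V_\lambda^\vee$ is the local system attached to $H^b(\frakn_P,V_\lambda^\vee)$. The cohomology sheaf $\mathscr{H}^b(\scrW_\bfa)$ is the sum of those constituents $F$ for which $\eta_F$ is retained at every adjacent face \cite[\S17]{GHM}.
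\item[(W2)] Let $i$ be the inclusion of the closure of a face $Y$. If $\bfa(Y)=0$, then $i^*\scrW_\bfa=0$. If $\bfa(Y)=1$, then $i^!\scrW_\bfa=0$. The first statement is clear. The second follows from it, because the Verdier dual of a weighted complex is a shift of the weighted complex with dual coefficients and complementary cut-offs \cite[\S20]{GHM}.
\item[(W3)] For the constant profile $\frac12$, the complex $R\phi_*\scrW_{1/2}$ is the intersection complex of $V_\lambda^\vee$ \cite[\S23]{GHM}. (One passes from $\Q$-simple groups to the general case by a finite cover and the K\"unneth formula.)
\end{enumerate}

\begin{Definition}
A profile $\bfa$ is \emph{admissible} if $\bfa(Y)$ depends only on the type of $Y$ and on whether $Y$ is positive, and if $\bfa\leq\frac12$ on the positive faces and $\bfa\geq\frac12$ on the others.
\end{Definition}

Formula \eqref{eq:Hecke} preserves special forms and their weights. If $\bfa$ is admissible, then by Lemma \ref{lem:stable} its value at $(z,gnt)$ is at most its value at $(z,g)$. Hence \eqref{eq:Hecke} gives maps of complexes $c_{1*}c_2^*\scrW_\bfa\to\scrW_\bfa$. These give an action of $T^+$ on the compactly supported cohomology of $\scrW_\bfa$ over any locally closed union of the pieces $X_P$.

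\begin{Proposition}\label{prop:profiles}
Let $\bfa\leq\bfa'$ be admissible profiles, and let $\theta$ have small slope for $\lambda$. Then the inclusion $\scrW_\bfa\subset\scrW_{\bfa'}$ induces an isomorphism
\[
H^{\bullet}(\XRBS,\scrW_\bfa)_\theta\cong H^{\bullet}(\XRBS,\scrW_{\bfa'})_\theta.
\]
\end{Proposition}
\begin{proof}
Filter $\XRBS$ by the pieces $X_P$ and apply the hypercohomology spectral sequence on each of them. All the groups involved are finite-dimensional. So it suffices to show that
\begin{equation}\label{eq:stratum}
H^a_c(X_P,\mathscr{H}^b(\scrW_\bfa))\to H^a_c(X_P,\mathscr{H}^b(\scrW_{\bfa'}))
\end{equation}
is an isomorphism on $\theta$-parts, for all $P$, $a$ and $b$.

Let $F$ be a constituent of $H^b(\frakn_P,V_\lambda^\vee)$. Since $N_P(\Q)$ is dense in $N_P(\A_f)$, the description of $X_P$ gives the usual Hecke-equivariant identification
\[
H^a_c(X_P,F)=\big(\Ind_{P(\Q_p)}^{G(\Q_p)}\sigma\big)^{K_p}=\Pi.
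\]
Here $\sigma^{K_M}$ is the group $H^a_c(-,F)$ of a finite union of locally symmetric spaces for $M_P$, of level $K_M$ at $p$. The representation $\sigma$ is defined over $L$. It is $F$-integral, the lattice being the image of $H^a_c(-,F^\circ)$.

The label $P'$ of $P\cdot g_p$ determines the labels of the adjacent faces. By (W1), the $F$-part of the source of \eqref{eq:stratum} is the $T^+$-stable subspace $\bigoplus\Pi_{P'}$ of $\Pi$, where $P'$ runs over the labels at which $\bfa$ retains $\eta_F$ on every adjacent face. The same holds for the target, with $\bfa'$ in place of $\bfa$. So \eqref{eq:stratum} is injective. Its cokernel is filtered by the blocks $\Pi_{P'}$ at which $\eta_F$ is retained by $\bfa'$ but not by $\bfa$.

Suppose that $(\Pi_{P'})_\theta\neq0$. Proposition \ref{prop:slope} gives $\langle\eta_F+\rho_P,\varpi_Q\rangle=-\langle\lambda+\rho,\varpi_Y\rangle$ for each adjacent face $Y$. An admissible profile therefore retains $\eta_F$ at $Y$ exactly when $Y$ is not positive. This condition is the same for $\bfa$ and $\bfa'$, so $\Pi_{P'}$ does not occur in the cokernel.
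\end{proof}

\subsection{Galois actions and the comparison theorem}\label{subsection:comparison}
Weighted complexes are transcendental objects. We now show that enough of them become algebraic on $\Xmin$. Given a profile $\bfa$, define a function on the boundary strata of $\Xmin$ by
\[
\bfp_\bfa(Z)=\begin{cases}
-\infty&\text{if }\bfa=0\text{ on some principal face of }Z,\\
\operatorname{codim}_{\CC}Z&\text{if }\bfa=\frac12\text{ on all principal faces of }Z,\\
+\infty&\text{otherwise.}
\end{cases}
\]
This is a non-decreasing function of the values of $\bfa$ on the principal faces. Let $\scrP_\bfa$ be the corresponding extension functor of Lemma \ref{lem:extension}. It is defined over $E'$. If $\bfa$ is admissible, then Lemma \ref{lem:stable} gives $\bfp_\bfa\circ c_2\leq\bfp_\bfa\circ c_1$. By Lemma \ref{lem:correspondence}, the correspondence $U_t$ then extends \emph{uniquely} to $\scrP_\bfa$, and this extension commutes with $\Gal_{E'}$ on cohomology.

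Let $\bfa_0$ be the profile which is $0$ on the positive faces and $1$ on the others.

\begin{Lemma}\label{lem:pushforward}
\begin{enumerate}
\item[(i)] Let $\bfa$ be a profile such that, whenever $\bfa(Y)=\frac12$, we have $\bfa=\frac12$ on all faces of smaller type than $Y$. Then $R\phi_*\scrW_\bfa=\scrP_\bfa(V_\lambda^\vee)\otimes\CC$.
\item[(ii)] Let $\jmath$ be the inclusion of $\XBS\smallsetminus\partial^+$ in $\XBS$. Then $R(\phi q)_*\jmath_!\calL=\scrP_{\bfa_0}(\calL)$ for every local system $\calL$ which is finite, or of finite rank over $L$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We check the defining conditions of $\scrP_\bfa$ along a stratum $Z$. The functors $i_Z^*$ and $i_Z^!$ commute with proper pushforward.

(i) If $\bfp_\bfa(Z)=-\infty$, then $i_Z^*R\phi_*\scrW_\bfa=0$ by (B1) and (W2). If $\bfp_\bfa(Z)=+\infty$, then $\bfa=1$ on some principal face, and $i_Z^!R\phi_*\scrW_\bfa=0$ for the same reason. In the remaining case, (B2) and the hypothesis show that $\scrW_\bfa=\scrW_{1/2}$ over a neighbourhood of $Z$. The required conditions are then those of the intersection complex, and they hold by (W3).

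(ii) Locally, $\XBS$ is a product $\R^a\times[0,\infty)^b$ with one half-line for each adjacent face. The sheaf $\jmath_!\calL$ is an exterior product. It is extended by zero on the half-lines of the positive faces, and constant on the other factors. So it vanishes on each closed positive face. Its $i^!$ to any other closed face vanishes too, since a constant sheaf on $[0,\infty)$ has no cohomology with support in $\{0\}$. We conclude by (B1).
\end{proof}

The uniqueness above shows that, for admissible profiles, these identifications respect the operators $U_t$.

\begin{Proposition}\label{prop:Galois}
Let $\calL$ be a profinite coefficient module, with continuous actions. Then $H^i_?(\calL)$ carries an action of $\Gal_{E'}$ which commutes with the $U_t$ and is functorial in $\calL$. This action is compatible with long exact sequences and with the maps $H^i_c\to H^i_+\to H^i$.
\end{Proposition}
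\begin{proof}
For finite $K_p$-modules, Lemma \ref{lem:pushforward}(ii) identifies $H^i_+(\calL)$ with the \'etale cohomology of $\scrP_{\bfa_0}(\calL)$, and $\scrP_{\bfa_0}$ is a triangulated functor. The constant profiles $0$ and $1$ do the same for $H^i_c$ and $H^i$. In general, $H^i_?(\calL)$ is the inverse limit of the finite groups $H^i_?(\calL/\calL')$, where $\calL'$ runs over the open $K_p$-submodules. For each $\calL'$ there is an $\calL''$ with $t_*\calL''\subset\calL'$. So $U_t$ is a limit of correspondences between finite local systems, to which Lemma \ref{lem:correspondence} applies. Finally, a short exact sequence of profinite modules is a limit of short exact sequences of finite ones.
\end{proof}

\begin{Theorem}\label{thm:comparison}
If $\theta$ has small slope for $\lambda$, there are isomorphisms $H^i_+(V_\lambda^\vee)_\theta\cong\IH^i(V_\lambda^\vee)_\theta$. They commute with the $U_t$, with $\Gal_{E'}$, and with the natural maps from $H^i_c$ and to $H^i$.
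\end{Theorem}
\begin{proof}
For $1\leq k\leq r$, let $\bfa_k$ be equal to $\frac12$ on the faces of type at most $k$, and equal to $\bfa_0$ on the others. Put $\bfb_k=\min(\bfa_{k-1},\bfa_k)$. All these profiles are admissible and satisfy the hypothesis of Lemma \ref{lem:pushforward}(i). By Lemma \ref{lem:extension}, the identity of $V_\lambda^\vee$ extends uniquely to a chain of morphisms
\[
\scrP_{\bfa_0}\leftarrow\scrP_{\bfb_1}\rightarrow\scrP_{\bfa_1}\leftarrow\cdots\leftarrow\scrP_{\bfb_r}\rightarrow\scrP_{\bfa_r}
\]
of \'etale complexes on $\Xmin_{E'}$. The first term computes $H^{\bullet}_+$, and the last one is the intersection complex. By uniqueness, these morphisms become over $\CC$ the pushforwards of the inclusions of weighted complexes. They are therefore isomorphisms on $\theta$-parts, by Proposition \ref{prop:profiles}. Uniqueness also gives the compatibility with $H^i_c$ and $H^i$.
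\end{proof}

\section{Overconvergent cohomology groups}\label{section:OC}
The constructions of \cite{AS08,Urb11,Han17} carry over to cohomology relative to $\partial^+$. We work over open polydiscs, so that the coefficients are profinite and Proposition \ref{prop:Galois} applies. This device is used in \cite{AIS15,CHJ17} and \cite[\S4.2]{DRW}.

\subsection{The weight space and distributions}
Choose a basis $\chi_1,\dots,\chi_s$ of $X^*(T)$, an algebraic weight $\lambda_0$ and a large integer $m$. Put $R=\calO_L[\![z_1,\dots,z_s]\!]$ and $\Lambda=R[1/p]$, and consider the character
\[
\kappa=\lambda_0\cdot\exp\Big(p^m\sum_iz_i\log\chi_i\Big)\colon T(\calO_L)\to R^\times.
\]
Its specialisations form an open polydisc $\calU$ of dimension $s=\dim T$. By restriction to the maximal compact subgroup of $T(\Q_p)$, these discs give a basis of neighbourhoods of $\lambda_0$ in weight space. If an algebraic weight $\lambda$ lies in $\calU$, then so does all of $\lambda+eX^*(T)$, for a suitable integer $e\geq1$.

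Let $A$ be the $p$-adic completion of $\calO(N)\otimes_{\calO_L}R$. We extend its elements to the Iwahori subgroup by the rule $f(\bar n\tau n)=\kappa(\tau)f(n)$, where $\bar n\in N^-$, $\tau\in T$ and $n\in N$. For large $m$, the formulas
\[
(f|k)(g)=f(gk^{-1}),\qquad(f|t)(n)=f(tnt^{-1})\qquad(k\in I,\ t\in T^+)
\]
define right actions on $A$. The monomials in the root coordinates of $N$ form an orthonormal basis of $A[1/p]$. The element $t$ multiplies a monomial of degree $\beta\geq0$ by $\beta(t)$. In particular, $t_0$ acts compactly.

The dual $D^\circ=\Hom_R(A,R)$ is a product of copies of $R$, and it is a profinite coefficient module. Put $D_\calU=D^\circ[1/p]$. The functor $D^\circ\otimes_R-$ is exact on finite $R$-modules and has profinite values. By Proposition \ref{prop:Galois}, the groups
\[
H^i_?(D_\calU\otimes_\Lambda J)
\]
thus form a $\delta$-functor on finite $\Lambda$-modules $J$, with commuting $\Lambda$-linear actions of $T^+$ and $\Gal_{E'}$. For $H^i_c$ and $H^i$, the whole group $\Gal_E$ acts, and so do the Hecke operators away from $p$.

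\subsection{Slope decompositions and classicality}\label{subsection:slopes}
Choose a finite triangulation of $\XBS$ in which the closed faces are subcomplexes. The relative singular cochains are then functorially homotopy equivalent to a bounded complex $C_?^{\bullet}(\calL)$ whose terms are finite sums of copies of $\calL$. The operator $U_{t_0}$ lifts to this complex as a matrix whose entries are integral combinations of operators $k\,t_{0*}k'$, with $k,k'\in K_p$. For $\calL=D_\calU$, this lift is the transpose of a compact operator on an orthonormalisable Banach $\Lambda$-module.

Only finitely many sets $\partial_\lambda^+$ occur as $\lambda$ varies. Consider the Fredholm determinant of $U_{t_0}$ on the sum of all the resulting complexes $C_?^{\bullet}(D_\calU)$. We call $(\calU,h)$ a \emph{slope datum} if this determinant has a slope-$\leq h$ factorisation over $\Lambda$. For given $\lambda_0$ and $h$, this holds once $m$ is large. By Riesz theory \cite{Buz07,AS08}, each complex then has a perfect direct summand $C_?^{\bullet,\leq h}$ such that
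\[
H^i_?(D_\calU\otimes_\Lambda J)^{\leq h}=H^i(C_?^{\bullet,\leq h}\otimes_\Lambda J).
\]
On cohomology, the slope decomposition is preserved by every linear map which commutes with $U_{t_0}$. We say that $x=(\lambda,\theta)$ \emph{belongs to} $(\calU,h)$ if $\lambda\in\calU$ and $v(\theta(t_0))\leq h$.

Let $\lambda\in\calU$ be dominant, and let $A_\lambda$ and $D_\lambda$ be the fibres of $A[1/p]$ and $D_\calU$ at $\lambda$. The algebraic induction $V_\lambda$ embeds in $A_\lambda$. This gives a surjection of coefficient modules $D_\lambda\to V_\lambda^\vee$.

\begin{Proposition}[Classicality]\label{prop:classicality}
If $\theta$ has small slope for $\lambda$, then $H^i_?(D_\lambda)_\theta\cong H^i_?(V_\lambda^\vee)_\theta$.
\end{Proposition}
\begin{proof}
We follow the usual argument. Let $\alpha_1,\dots,\alpha_l$ be the simple roots, with root subgroups $u_j$, and put $n_j=\langle\lambda,\alpha_j^\vee\rangle+1$. The first BGG operators
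\[
(\Theta_jf)(g)=\Big(\frac{d}{da}\Big)^{n_j}f(u_j(a)g)\Big|_{a=0}
\]
commute with right translations, and they lower the degree by $n_j\alpha_j$. Their common kernel is $V_\lambda$ (see \cite[\S3]{Urb11}). Let $A_j\subset A_\lambda$ be the common kernel of $\Theta_1,\dots,\Theta_j$. It is stable under $I$ and $T^+$, and it is the completed orthogonal sum of its homogeneous parts. Only degrees $\beta\geq n_j\alpha_j$ occur in $A_{j-1}/A_j$. So $t$ has norm at most $|\alpha_j(t)|^{n_j}$ on this quotient.

Choose $t$ as in \eqref{eq:small} for $\alpha_j$. By a geometric series, $U_t-\theta(t)$ is invertible on the bounded relative cochains with values in $(A_{j-1}/A_j)^\vee$. Hence the cohomology of this module has no $\theta$-part. The element $t_0$ is compact on all the $A_j$ and their quotients. We may therefore pass to finite-dimensional slope parts in the long exact sequences, and the result follows.
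\end{proof}

\section{Intersection cohomology in families}\label{section:main}
We collect the arithmetic and automorphic inputs in \S\ref{subsection:purity} and \S\ref{subsection:automorphic}. The main theorem is proved in \S\ref{subsection:flat}, and its applications are given in \S\ref{subsection:applications}.

\subsection{Purity}\label{subsection:purity}
The next statement is well known for data of abelian type. We include an argument that covers all data.

\begin{Proposition}\label{prop:purity}
There are a number $w\in\Q$ and a Frobenius element $\varphi\in\Gal_{E'}$ such that, for all $i$, the eigenvalues of $\varphi$ are Weil numbers
\begin{enumerate}
\item[(i)] of weight $w+i$ on $\IH^i(V_\lambda^\vee)$;
\item[(ii)] of weight at most $w+i$ on $H^i_c(V_\lambda^\vee)$;
\item[(iii)] of weight less than $w+i$ on the kernel of $H^i_c(V_\lambda^\vee)\to\IH^i(V_\lambda^\vee)$.
\end{enumerate}
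\end{Proposition}
\begin{proof}
We first spread out the sheaf $V_\lambda^\vee$, as in \cite[Proposition 4.1]{LZ17} and \cite{KP}. Let $\mathfrak{X}$ be a smooth model of $X_{E'}$ over $\calO_{E'}[1/n]$ which has a smooth compactification with a relative normal crossings boundary. We take $n$ divisible by every prime that divides the pro-order of $K_p$. On each component, choose an $E'$-rational special point. The Galois representation at such a point is abelian, hence unramified almost everywhere. After enlarging $n$, these points extend to sections, and their representations are unramified away from $n$. Grothendieck's specialisation theorem for prime-to-$\ell$ fundamental groups now shows that $V_\lambda^\vee$ extends to a lisse sheaf on $\mathfrak{X}$. It also shows that the geometric monodromy group is the same on every fibre.

By Borel's density theorem, the geometric monodromy of each component is Zariski dense in $G^{\mathrm{der}}$. So the sheaf is geometrically irreducible on each component. Its determinant comes from the Shimura variety of the torus $G/G^{\mathrm{der}}$. By the reciprocity law, it is given on all components by one algebraic Hecke character, whose weight we write as $w\dim V_\lambda$. On a closed fibre of $\mathfrak{X}$, a constant twist of $V_\lambda^\vee$ thus has trivial determinant. That twist is pure of weight $0$ by Lafforgue's theorem (\cite[\S VII]{Laf02}, completed in \cite[\S1]{Del12}). Hence $V_\lambda^\vee$ is pure of weight $w$ on every closed fibre.

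By generic base change \cite{Hub97}, the groups in the statement can be computed on the fibre at almost any place. Let $\varphi$ be a Frobenius element at such a place. Then (ii) is Deligne's theorem \cite{Del80}. Part (i) follows from the purity of the intersection complex \cite[\S5.3--5.4]{BBD} and the properness of $\Xmin$. The kernel in (iii) is a quotient of the degree $i-1$ cohomology of the intersection complex restricted to $\Xmin\smallsetminus X$. That group has weights at most $w+i-1$.
\end{proof}

\subsection{The discrete spectrum}\label{subsection:automorphic}
Let $K_\infty\subset G(\R)$ be the stabiliser of a point of $\mathbb{D}$. By Zucker's conjecture, proved in \cite{Loo88,SS90}, and by \cite{BC83}, there is a Hecke-equivariant isomorphism
\begin{equation}\label{eq:Matsushima}
\IH^i(V_\lambda^\vee)\otimes\CC\cong\bigoplus_\pi m_{\mathrm{disc}}(\pi)\,H^i(\mathfrak{g},K_\infty;\pi_\infty\otimes V_\lambda^\vee)\otimes\pi_f^K.
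\end{equation}
Here $\pi$ runs over the discrete automorphic representations with the appropriate central character at infinity. We use four further known results.
\begin{enumerate}
\item[(A1)] The cuspidal part of \eqref{eq:Matsushima} lies in the image of $H^i_c$ and injects into $H^i$ \cite{Bor81}.
\item[(A2)] A representation $\pi_\infty$ which contributes to \eqref{eq:Matsushima} has cohomology only in degree $d$ if and only if it is in the discrete series modulo the centre. This is always the case when $\lambda$ is regular \cite{VZ84}.
\item[(A3)] If $\pi$ is discrete and $\pi_\infty$ is essentially tempered, then $\pi$ is cuspidal \cite{Wal84}.
\item[(A4)] If $\lambda$ is regular, then $H^i(V_\lambda^\vee)=0$ for $i<d$, and dually $H^i_c(V_\lambda^\vee)=0$ for $i>d$ \cite{LS04,Sap05}.
\end{enumerate}

\subsection{Flatness and control}\label{subsection:flat}
Let $x=(\lambda,\theta)$ belong to a slope datum $(\calU,h)$. Let $S$ be the completion of $\Lambda$ at $\lambda$. It is a regular local ring with maximal ideal $\frakm$ and residue field $L$. If $H$ is a finite $\Lambda$-module with an action of $T^+$, we write $H_x$ for the direct summand of $H\otimes_\Lambda S$ on which all the $U_t-\theta(t)$ are topologically nilpotent. The functor $H\mapsto H_x$ is exact.

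\begin{Theorem}\label{thm:main}
Let $\lambda$ be dominant and let $\theta$ have small slope for $\lambda$.
\begin{enumerate}
\item[(i)] We have $\IH^i(V_\lambda^\vee)_\theta=0$ for $i\neq d$. The space $\IH^d(V_\lambda^\vee)_\theta$ is cuspidal, and it maps isomorphically onto $H^d_!(V_\lambda^\vee)_\theta$.
\item[(ii)] We have $\bbH^i_x=0$ for $i\neq d$. The $S$-module $\bbH^d_x$ is free, and specialisation gives a Hecke- and $\Gal_E$-equivariant isomorphism $\bbH^d_x/\frakm\bbH^d_x\cong\IH^d(V_\lambda^\vee)_\theta$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Throughout, $H_+$ is taken relative to $\partial_\lambda^+$. Put $\mathsf{H}^i_?=H^i_?(D_\calU)^{\leq h}$. For an $S$-module $J$ of finite length, put
\[
\mathsf{T}^i_?(J)=H^i_?(D_\calU\otimes_\Lambda J)^{\leq h}_\theta.
\]
These are finite-dimensional over $L$, and they form a $\delta$-functor with an action of $\varphi$. Since $C_?^{\bullet,\leq h}$ is perfect, we have $(\mathsf{H}^i_?)_x=\varprojlim_n\mathsf{T}^i_?(S/\frakm^n)$. Proposition \ref{prop:classicality} and Theorem \ref{thm:comparison} give $\varphi$-equivariant isomorphisms
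\begin{equation}\label{eq:fibres}
\mathsf{T}^i_c(L)\cong H^i_c(V_\lambda^\vee)_\theta,\qquad\mathsf{T}^i_+(L)\cong\IH^i(V_\lambda^\vee)_\theta.
\end{equation}

\step{Step 1: The generic fibre.}
We claim that the following $\Lambda$-modules are torsion: the modules $\mathsf{H}^i_+$ for $i\neq d$, the cokernel of $\mathsf{H}^d_c\to\mathsf{H}^d_+$, and the kernel of $\mathsf{H}^d_+\to\mathsf{H}^d$. As $\Lambda$ is a domain, it is enough to find one point at which their localisations vanish.

Take $\lambda'=\lambda+2n(\lambda+\rho)$, where $n$ is a large multiple of $e$. This is a regular weight in $\calU$. Since $\lambda'+\rho$ is a positive multiple of $\lambda+\rho$, we have $\partial^+_{\lambda'}=\partial^+_\lambda$. For large $n$, every $\theta'$ with $v(\theta'(t_0))\leq h$ has small slope for $\lambda'$. So the fibres at $\lambda'$ of our three perfect complexes compute the slope-$\leq h$ parts of $H^{\bullet}_c(V_{\lambda'}^\vee)$, $\IH^{\bullet}(V_{\lambda'}^\vee)$ and $H^{\bullet}(V_{\lambda'}^\vee)$.

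Localise at $\lambda'$ and replace the three complexes by minimal ones. By (A2) and (A4), they lie in degrees $\leq d$, in degree $d$, and in degrees $\geq d$ respectively. By (A2) and (A3), the group $\IH^d(V_{\lambda'}^\vee)$ is cuspidal. So on the fibres in degree $d$, the first map is surjective and the second is injective, by (A1). Nakayama's lemma shows that the first map is surjective. The second is a map of finite free modules over a local ring which is injective on the fibre, so it is injective. This proves the claim.

\step{Step 2: Flatness.}
By \eqref{eq:fibres}, Proposition \ref{prop:purity}(i) and induction on the length of $J$, all eigenvalues of $\varphi$ on $\mathsf{T}^i_+(J)$ have weight $w+i$. The connecting maps $\mathsf{T}^i_+(J'')\to\mathsf{T}^{i+1}_+(J')$ commute with $\varphi$, so they vanish. Thus each $\mathsf{T}^i_+$ is an exact $S$-linear functor.

By right exactness, $\mathsf{T}^i_+(J)=\mathsf{T}^i_+(S/\frakm^n)\otimes_SJ$ whenever $\frakm^nJ=0$. By left exactness, $\mathsf{T}^i_+(S/\frakm^n)$ is then flat, hence free, over $S/\frakm^n$. Passing to the limit, we find that $(\mathsf{H}^i_+)_x$ is free over $S$ and that
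\begin{equation}\label{eq:basechange}
\mathsf{T}^i_+(J)=(\mathsf{H}^i_+)_x\otimes_SJ.
\end{equation}

\step{Step 3: Proof of (i).}
For $i\neq d$, the module $(\mathsf{H}^i_+)_x$ is both free and torsion, so it is zero. By \eqref{eq:fibres} and \eqref{eq:basechange}, we get $\IH^i(V_\lambda^\vee)_\theta=0$. Suppose that $\pi$ contributes to the $\theta$-part of \eqref{eq:Matsushima}. Then $\pi_\infty$ has cohomology only in degree $d$, so $\pi$ is cuspidal by (A2) and (A3). The rest of (i) follows from (A1).

\step{Step 4: The map $(\mathsf{H}^d_c)_x\to(\mathsf{H}^d_+)_x$ is surjective.}
Write $\mathsf{M}=(\mathsf{H}^d_+)_x$. Let $\mathsf{F}(J)\subset\mathsf{T}^d_c(J)$ be the summand on which $\varphi$ has weight $w+d$. By Proposition \ref{prop:purity}(ii), the weights of $\mathsf{T}^{d-1}_c(J)$ are less than $w+d$. So $\mathsf{F}$ is left exact. The natural map
\[
\mathsf{F}(J)\to\mathsf{T}^d_+(J)=\mathsf{M}\otimes_SJ
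\]
is injective for $J=L$, by Proposition \ref{prop:purity}(iii). By induction on the length, it is injective for all $J$, and we regard it as an inclusion. Since its target is pure, $\mathsf{F}(J)$ is the whole image of $\mathsf{T}^d_c(J)$.

By Step 1, some non-zero $f\in\Lambda$ kills the cokernel of $\mathsf{H}^d_c\to\mathsf{H}^d_+$. Hence
\[
f\cdot(\mathsf{M}\otimes_SJ)\subset\mathsf{F}(J)\qquad\text{for all }J.
\]
The injective hull of $J$ is divisible, and it is a union of modules of finite length. So there is a module $J'\supset J$ of finite length with $J\subset fJ'$. Let $y\in\mathsf{M}\otimes_SJ$. Then $y$ lies in $f\cdot(\mathsf{M}\otimes_SJ')$, and therefore in $\mathsf{F}(J')$. Its image in $\mathsf{F}(J'/J)\subset\mathsf{M}\otimes_S(J'/J)$ is zero, so $y\in\mathsf{F}(J)$ by left exactness.

Thus $\mathsf{T}^d_c(J)\to\mathsf{T}^d_+(J)$ is surjective for all $J$. We take $J=S/\frakm^n$ and pass to the limit. This preserves surjectivity, because all the terms are finite-dimensional.

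\step{Step 5: Proof of (ii).}
The map $\mathsf{H}^i_c\to\mathsf{H}^i$ factors through $\mathsf{H}^i_+$. So $\bbH^i_x=0$ for $i\neq d$, by Step 3. The kernel of $\mathsf{M}\to(\mathsf{H}^d)_x$ is a torsion submodule of a free module, so it is zero. Together with Step 4, this gives $\bbH^d_x=\mathsf{M}$, which is free. By \eqref{eq:fibres}, \eqref{eq:basechange} and (i), the two natural maps
\[
\bbH^d_x/\frakm\bbH^d_x\longrightarrow H^d_!(V_\lambda^\vee)_\theta\longleftarrow\IH^d(V_\lambda^\vee)_\theta
\]
are isomorphisms. Both commute with all Hecke operators and with $\Gal_E$.
\end{proof}

\subsection{Automorphic representations and eigenvarieties}\label{subsection:applications}
Let $\pi$ be a discrete automorphic representation with $H^{\bullet}(\mathfrak{g},K_\infty;\pi_\infty\otimes V_\lambda^\vee)\neq0$. A \emph{refinement} of $\pi$ is a character $\theta\colon T^+\to\overline{\Q}_p^\times$ which occurs for the operators $\lambda(t)[K_ptK_p]$ on $\pi_p^{K_p}$, for some $K_p$ as in \S\ref{subsection:prelim}. Given a refinement, we choose a neat level $K=K^pK_p$ with $(\pi_f^K)_\theta\neq0$.

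\begin{Corollary}\label{cor:automorphic}
If $\pi$ has a refinement of small slope, then $\pi$ is cuspidal and $\pi_\infty$ is in the discrete series modulo the centre.
\end{Corollary}
\begin{proof}
By \eqref{eq:Matsushima} and Theorem \ref{thm:main}(i), the representation $\pi_\infty$ has cohomology only in degree $d$. Now apply (A2) and (A3).
\end{proof}

Let $\mathbb{T}\subset\End_\Lambda(\bigoplus_i\bbH^i)$ be the $\Lambda$-algebra generated by the $U_t$ and the spherical Hecke operators away from $p$. Its spectrum gives the piece over $(\calU,h)$ of the eigenvariety of interior cohomology.

\begin{Corollary}\label{cor:families}
Let $(\calU,h)$ be a slope datum.
\begin{enumerate}
\item[(i)] Let $\theta$ be a small-slope refinement of $\pi$ such that $x=(\lambda,\theta)$ belongs to $(\calU,h)$. Then $(\pi,\theta)$ defines a point of $\operatorname{Spec}\mathbb{T}$. Every irreducible component through this point surjects onto $\operatorname{Spec}\Lambda$, and so has dimension $\dim T$.
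\item[(ii)] The cuspidal cohomology $H^{\bullet}_{\mathrm{cusp}}(V_\lambda^\vee)^{\leq h}$ has the same dimension for all dominant $\lambda\in\calU$, regular or not, such that $h<(\langle\lambda,\alpha^\vee\rangle+1)\langle\alpha,t_0\rangle$ for all simple $\alpha$.
\end{enumerate}
\end{Corollary}
\begin{proof}
By Theorem \ref{thm:main}(ii), the eigensystem of $(\pi,\theta)$ occurs in the fibre of $\bbH^d$ at $\lambda$, so it defines a point. The algebra $\mathbb{T}_x$ acts faithfully on the free $S$-module $\bbH^d_x$. Hence the local ring of $\mathbb{T}$ at this point is $\Lambda$-torsion-free, and its minimal primes lie over the zero ideal of $\Lambda$. As $\mathbb{T}$ is finite over $\Lambda$, this proves (i).

In (ii), every $\theta$ with $v(\theta(t_0))\leq h$ has small slope for $\lambda$. Summing Theorem \ref{thm:main} over these $\theta$, we see that the dimension in question is the generic rank of $\bbH^d$.
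\end{proof}

\appendix
\section{Extensions across a stratification}
We recall a special case of the gluing formalism of \cite[\S1.4]{BBD}. Let $\overline{X}$ be a variety over a subfield of $\CC$, and let $X\subset\overline{X}$ be open. Suppose that the complement is divided into finitely many strata $i_Z\colon Z\to\overline{X}$, the closure of each being a union of strata. We work with bounded constructible complexes, \'etale or analytic, whose coefficients are finite or lie in a field of characteristic zero.

\subsection{Basic definitions and properties}
Let $\bfp$ be a function from the set of boundary strata to $\Z\cup\{\pm\infty\}$. We use the convention $D^{<-\infty}=D^{>+\infty}=0$.

\begin{Lemma}\label{lem:extension}
\begin{enumerate}
\item[(i)] If $i_Z^*\mathscr{A}\in D^{<\bfp(Z)}$ and $i_Z^!\mathscr{B}\in D^{>\bfp(Z)}$ for all $Z$, then $\Hom(\mathscr{A},\mathscr{B})=\Hom(\mathscr{A}|_X,\mathscr{B}|_X)$.
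\item[(ii)] Each complex $\calL$ on $X$ has an extension $\scrP_\bfp(\calL)$ which satisfies both conditions in (i). It is unique up to unique isomorphism, and it commutes with extension of the base field and with analytification.
\item[(iii)] If $\bfp\leq\bfp'$, the identity of $\calL$ extends uniquely to a map $\scrP_\bfp(\calL)\to\scrP_{\bfp'}(\calL)$. If $\bfp$ takes only infinite values, then $\scrP_\bfp$ is a triangulated functor.
\end{enumerate}
\end{Lemma}
\begin{proof}
We add one stratum at a time, so we may assume that there is a single closed stratum $i$, with open complement $j$. In the exact sequence
\[
\Hom(i^*\mathscr{A},i^!\mathscr{B})\to\Hom(\mathscr{A},\mathscr{B})\to\Hom(j^*\mathscr{A},j^*\mathscr{B})\to\Hom(i^*\mathscr{A},i^!\mathscr{B}[1]),
\]
the outer terms vanish for degree reasons. This proves (i), and with it all the uniqueness statements. For existence, take the fibre of $Rj_*\calL\to i_*\tau_{\geq\bfp}i^*Rj_*\calL$. The compatibilities are those of $Rj_*$. For $\bfp=-\infty$ this fibre is $j_!\calL$, and for $\bfp=+\infty$ it is $Rj_*\calL$.
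\end{proof}

If $X$ is smooth, $\calL$ is a local system, the stratification is adapted to $\calL$, and $\bfp(Z)=\operatorname{codim}Z$, then $\scrP_\bfp(\calL)$ is the intersection complex.

\subsection{Correspondences}
Let $c_1,c_2\colon\overline{X}{}'\to\overline{X}$ be finite morphisms with $c_1^{-1}(X)=c_2^{-1}(X)$. We view $\bfp$ as a function on the points of the boundary.

\begin{Lemma}\label{lem:correspondence}
Suppose that $\bfp\circ c_2\leq\bfp\circ c_1$. Then every map $c_{1*}c_2^*\calL\to\calL'$ on $X$ extends uniquely to a map $c_{1*}c_2^*\scrP_\bfp(\calL)\to\scrP_\bfp(\calL')$. If all the data are defined over a number field, the induced map on geometric cohomology is Galois-equivariant.
\end{Lemma}
\begin{proof}
The stalk of $c_{1*}c_2^*\scrP_\bfp(\calL)$ at a geometric boundary point $z$ is the sum of the stalks of $\scrP_\bfp(\calL)$ at the points $c_2(z')$ with $c_1(z')=z$. It therefore lies in degrees less than $\bfp(z)$. Now apply Lemma \ref{lem:extension}(i), over the field of definition.
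\end{proof}

\begin{thebibliography}{BSW21}
\bibitem[AIS15]{AIS15} F. Andreatta, A. Iovita, G. Stevens, \emph{Overconvergent Eichler--Shimura isomorphisms}, J. Inst. Math. Jussieu 14 (2015).
\bibitem[AS08]{AS08} A. Ash, G. Stevens, \emph{$p$-adic deformations of arithmetic cohomology}, preprint (2008).
\bibitem[BSW21]{BSW21} D. Barrera Salazar, C. Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, Math. Z. 299 (2021).
\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bor81]{Bor81} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14 (1981).
\bibitem[BC83]{BC83} A. Borel, W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[BS73]{BS73} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
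\bibitem[BP21]{BP} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[Buz07]{Buz07} K. Buzzard, \emph{Eigenvarieties}, in: $L$-functions and Galois representations, LMS Lecture Note Ser. 320 (2007).
\bibitem[CHZ26]{CHZ} A. Caraiani, L. Hamann, M. Zhang, \emph{Intersection cohomology of Igusa stacks}, arXiv:2607.25889.
\bibitem[CHJ17]{CHJ17} P. Chojecki, D. Hansen, C. Johansson, \emph{Overconvergent modular forms and perfectoid Shimura curves}, Doc. Math. 22 (2017).
\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Del12]{Del12} P. Deligne, \emph{Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. 12 (2012).
\bibitem[DRW25]{DRW} H. Diao, G. Rosso, J.-F. Wu, \emph{Overconvergent Eichler--Shimura morphisms for $\mathrm{GSp}_4$}, arXiv:2506.02643.
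\bibitem[GHM94]{GHM} M. Goresky, G. Harder, R. MacPherson, \emph{Weighted cohomology}, Invent. Math. 116 (1994).
\bibitem[GM03]{GM03} M. Goresky, R. MacPherson, \emph{The topological trace formula}, J. reine angew. Math. 560 (2003).
\bibitem[Han17]{Han17} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, with an appendix by J. Newton, J. reine angew. Math. 730 (2017).
\bibitem[Hid86]{Hid86} H. Hida, \emph{Galois representations into $\mathrm{GL}_2(\Z_p[\![X]\!])$ attached to ordinary cusp forms}, Invent. Math. 85 (1986).
\bibitem[Hub97]{Hub97} A. Huber, \emph{Mixed perverse sheaves for schemes over number fields}, Compositio Math. 108 (1997).
\bibitem[KP23]{KP} C. Klevdal, S. Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on Shimura varieties}, arXiv:2303.03863.
\bibitem[Kos61]{Kos61} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).
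\bibitem[Laf02]{Laf02} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LS04]{LS04} J.-S. Li, J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).
\bibitem[LZ17]{LZ17} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).
\bibitem[Loo88]{Loo88} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).
\bibitem[Mor08]{Mor08} S. Morel, \emph{Complexes pond\'er\'es sur les compactifications de Baily--Borel: le cas des vari\'et\'es de Siegel}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Oht95]{Oht95} M. Ohta, \emph{On the $p$-adic Eichler--Shimura isomorphism for $\Lambda$-adic cusp forms}, J. reine angew. Math. 463 (1995).
\bibitem[Pin90]{Pin90} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209 (1990).
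\bibitem[Sap05]{Sap05} L. Saper, \emph{$\mathscr{L}$-modules and the conjecture of Rapoport and Goresky--MacPherson}, Ast\'erisque 298 (2005).
\bibitem[SS90]{SS90} L. Saper, M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).
\bibitem[TU99]{TU99} J. Tilouine, E. Urban, \emph{Several-variable $p$-adic families of Siegel--Hilbert cusp eigensystems and their Galois representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 32 (1999).
\bibitem[Urb11]{Urb11} E. Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).
\bibitem[VZ84]{VZ84} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\bibitem[Wal84]{Wal84} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in: Operator algebras and group representations II, Pitman (1984).
\end{thebibliography}

\end{document}
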